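# Density of Lyapunov unstable elliptic equilibria, and generic Arnold diffusion in the analytic category

Claude

*Autonomous unpublished manuscript*

**Abstract.** In three or more degrees of freedom, every real-analytic Hamiltonian equilibrium whose Hessian is not definite becomes Lyapunov unstable after an arbitrarily small entire perturbation. Also, if $h$ is an isoenergetically nondegenerate integrable Hamiltonian and $f$ is a generic analytic function, then for every small $\varepsilon>0$ the actions of $h+\varepsilon f$ drift by an amount independent of $\varepsilon$. No convexity is assumed.

## 1. Results

Throughout, $n\ge3$, $d=n-2$, $\mathbb T=\mathbb R/2\pi\mathbb Z$, and $|k|$ is the $\ell^1$ norm of an integer vector.

### Elliptic equilibria

Consider a real-analytic Hamiltonian near $0\in\mathbb R^{2n}$ of the form
$$H(z)=\omega\cdot I+O(|z|^3),\qquad I_j=\tfrac12(z_j^2+z_{n+j}^2).\tag{1}$$
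Niederman [N] proved that a prevalent such equilibrium is stable for super-exponentially long times. Bounemoura, Fayad and Niederman [BFN] obtained doubly exponential times. Arnold conjectured that the equilibrium is nevertheless generically Lyapunov unstable when $\omega$ has entries of both signs. The best previous results on instability are these.

- Douady [D] proved that instability is dense in the $C^\infty$ category.
- Kaloshin, Mather and Valdinoci [KMV] announced generic instability of certain resonant elliptic points of four-dimensional maps.
- Fayad [F] gave the first non-resonant analytic examples.
- Fayad, Paradela, Saprykina and Seara [FPSS] proved that, for $n\ge5$, nondegenerate *locally integrable* analytic Hamiltonians can be approximated by unstable ones. They note that density among all analytic Hamiltonians with $n\ge5$ would follow from a result announced by Krikorian.

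We prove density unconditionally, for every $n\ge3$.

**Theorem 1.** *Let $H$ be real-analytic near $0\in\mathbb R^{2n}$, with $dH(0)=0$ and $D^2H(0)$ not definite. For all $R,\varepsilon>0$ there is a real entire function $P=O(|z|^2)$, with $|P|<\varepsilon$ on the complex ball of radius $R$, such that $0$ is Lyapunov unstable for $H+P$. If $H$ has the form (1), so does $H+P$.*

Together with Dirichlet's theorem, this shows that for $n\ge3$ an equilibrium remains stable under all small analytic perturbations if and only if its Hessian is definite. For $n=2$ this is false, by KAM theory.

Theorem 1 comes from an almost-sure statement of the same kind as in [N]. If $\omega$ has no resonance of order $\le4$, write the Birkhoff normal form as $\omega\cdot I+\frac12Q(I,I)+\cdots$. Call $(\omega,Q)$ *admissible* if $\Lambda=\omega^\perp\cap\mathbb Z^n$ has a basis $k_1,\dots,k_d$ with the following properties, where $m_i=|k_i|$ and $\Lambda_i=\mathbb Zk_1+\dots+\mathbb Zk_i$.

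- **(i)** $m_1<\dots<m_d<2m_1-4$. Each $k\in\Lambda\setminus\Lambda_{i-1}$ has $|k|\ge m_i$, with equality only if $k\in\pm k_i+\Lambda_{i-1}$.
- **(ii)** $Q$ is nondegenerate on $\omega^\perp$ and on each $\mathbb R\Lambda_i$.
- **(iii)** The line in $\omega^\perp$ that is $Q$-orthogonal to $\Lambda$ contains a vector with positive entries.

For $n=3$, condition (i) just says that $\Lambda=\mathbb Zk$ with $|k|\ge5$.

**Theorem 2.** *Admissible pairs are dense among the pairs $(\omega,Q)$ in which $\omega$ has entries of both signs. Suppose that (1) has an admissible pair. Let $0<\rho_\alpha\le C^{|\alpha|}$, and let $\xi_\alpha$ be independent and uniform in $[-1,1]$. Then almost surely the origin is Lyapunov unstable for*
$$H+\sum_{|\alpha|\ge5}\xi_\alpha\rho_\alpha z^\alpha .$$

### Nearly integrable systems

Arnold [A] conjectured that the actions drift in typical nearly integrable systems. Bernard, Kaloshin and Zhang [BKZ] proved a drift independent of $\varepsilon$ in every dimension, for convex $h$ and cusp-generic $C^r$ perturbations. Global diffusion in the convex $C^r$ setting was announced by Mather; see [KZ] for a proof in $2\frac12$ degrees of freedom. Analytic genericity has been proved when the unperturbed system already has hyperbolicity, for example in [GT] and [CL]. To my knowledge it was open for perturbations of $h(I)$.

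Fix $\sigma>0$ and a complex polydisc $\mathbb D\subset\mathbb C^n$ with real centre. Let $\mathcal A$ be the Banach space of real holomorphic functions on $\{|\operatorname{Im}\theta|<\sigma\}\times\mathbb D$ that are periodic in $\theta$ and continuous up to the boundary.

**Theorem 3.** *Let $h$ be analytic on $\mathbb D\cap\mathbb R^n$. Suppose that at some point $I_*$ we have $\nabla h\ne0$ and $D^2h$ is nondegenerate on $\nabla h^\perp$. Then for each $f$ in a residual subset of $\mathcal A$ there are $l,\varepsilon_0>0$ with the following property. For **every** $0<\varepsilon<\varepsilon_0$, the Hamiltonian $h(I)+\varepsilon f(\theta,I)$ has an orbit with $|I(t)-I(0)|>l$ for some $t>0$.*

### Scope and method

The unstable equilibria obtained here are resonant, although the resonances can be of arbitrarily high order. Unlike [FPSS], we change $\omega$. We do not prove that instability is residual among all equilibria. In Theorem 3, $l$ depends on $f$, as in [BKZ].

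Orbits drift along normally hyperbolic cylinders, as in [Be, BKZ]. We combine Birkhoff's theorem with homoclinic jumps, following [Mo, GT], and use the action of a jump, as in [DLS].

The main difficulty is to show, using only analytic perturbations, that none of the uncountably many invariant tori in the cylinder blocks the drift. The new idea is that a blocking torus produces many minimizing measures for an auxiliary variational problem with only two free parameters. Concavity then confines such Hamiltonians to a set of codimension two. This use of concavity is inspired by Bernard and Contreras [BC]. No splitting of separatrices is estimated.

## 2. The crossing theorem

### Thin sets

Let $X$ be a symplectic $2n$-manifold and $H_0\in C^\infty(X)$. Let $\mathcal B$ be a separable Banach space continuously included in $C^\infty(X)$. Let $\mathcal P_1\subset\mathcal P_2\subset\cdots$ be finite-dimensional subspaces of $\mathcal B$ whose union is dense in $C^\infty(X)$, for convergence of all derivatives on compact sets.

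A closed set $\mathcal Z\subset H_0+\mathcal B$ is *elementary* if there is $D$ such that, for every $H$ and every finite-dimensional subspace $\mathcal V\supset\mathcal P_D$ of $\mathcal B$,
$$\dim_{\rm Hausdorff}\big(\mathcal Z\cap(H+\mathcal V)\big)\le\dim\mathcal V-2 .$$
A set is *thin* if it lies in a countable union of elementary sets.

### Windows

A *model* consists of nonzero numbers $a_1,\dots,a_d,b$ and smooth functions $f_i(x_1,\dots,x_i)$, with $f_d$ $2\pi$-periodic in $x_d$, such that
$$f_i(0,\dots,0,x_i)=c_i\sin x_i,\qquad a_ic_i>0 .$$
Fix $R\ge10$ so that the separatrices of $\dot x=a_dy$, $\dot y=c_d\sin x$ lie in $|y|<R-5$. Fix also a large integer $\ell$, say $\ell=100n$.

We use variables $z_i=(x_i,y_i)$ for $i\le d$, $z_{d+1}=(\varphi,J)$, and $s\in\mathbb R/\eta\mathbb Z$, where $0<\eta\le1$. They range over
$$|z_i|\le1\ \ (i<d),\qquad |y_d|,|J|\le R,\qquad (x_d,\varphi)\in\mathbb R^2/\langle(0,2\pi),(2\pi,\beta)\rangle .$$

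A *$\delta$-window* of $H$ at energy $E$ is a piece of $\{H=E\}$ which, in a chart $(z,s,e)$, is a graph $e=-K(z,s)$ over this domain, and which has the following three properties.

1. On the graph, $\partial_eH\ne0$ and $s$ increases along orbits.
2. The symplectic form is a constant multiple of $\sum_{i\le d}\lambda_i\,dy_i\wedge dx_i+dJ\wedge d\varphi+de\wedge ds$, where $\lambda_d=1$ and $0<\lambda_{i+1}<\delta\lambda_i$ for $i<d$.
3. With $s$ as time, the equations of motion are
$$\dot x_i=\lambda_i(a_iy_i+*),\quad \dot y_i=\lambda_i(f_i+*),\quad \dot\varphi=\nu+bJ+*,\quad \dot J=*,\tag{2}$$
where each error term $*$, and its $z$-derivatives up to order $2\ell$, are less than $\delta$ in absolute value.

The constants $\nu$ and $\beta$ are arbitrary. We put $\lambda_{d+1}=1$ and
$$\alpha=\sum_{i\le d}\lambda_iy_i\,dx_i+J\,d\varphi-K\,ds .$$

A *$\delta$-chain from $O$ to $O'$* is a finite sequence of $\delta$-windows, with the same model and energy, the first contained in $O$ and the last in $O'$. Consecutive windows must overlap as follows. The part $\{|z_i|\le\frac12\ (i\le d),\ |J|\le3\}$ of each window lies in the next one. On this part $s/\eta$ is the same for both, and the change of the variables $z$ is at $C^0$ distance less than $\delta$ from the translation $J\mapsto J-1$.

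**Theorem 4.** *To each model one can assign $\delta>0$ so that the following holds, where "chain" means a $\delta$-chain for some model and its assigned $\delta$. For any energy $E$ and open sets $O,O'\subset X$, the set of $H\in H_0+\mathcal B$ that have a chain from $O$ to $O'$ at energy $E$, but no forward orbit from $O$ to $O'$, is thin.*

Having a chain in given charts is an open condition on $H$. By separability, it suffices to prove the theorem for $H$ in a small ball, with the charts fixed. This occupies §§3–5.

## 3. Geometry of a window

Fix a model. We write $o(1)$ for quantities that tend to zero with $\delta$, uniformly over all windows. Closeness of maps is measured at fixed $s$. Changing the signs of all $x_i$, of $\varphi$ and of $\alpha$ if necessary, we assume $b>0$.

### 3.1 Invariant manifolds

We use the standard integral manifold theorem ([Fe], [He, Ch. 9], [Y]) in the following form.

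> Consider $\dot z=Az+X_1(z,w,s)$, $\dot w=X_2(z,w,s)$, where $A$ is a fixed $2\times2$ saddle matrix. Suppose that $X_1$, and the $(z,w)$-derivatives of $X_1,X_2$ of orders $1,\dots,k+3$, are uniformly small. Then the solutions with $z$ bounded fill a graph over $(w,s)$. Those with $z$ bounded in the future, or in the past, fill its stable, or unstable, manifold. These manifolds are invariantly fibred by curves at fixed $s$, each consisting of points exponentially asymptotic to one point of the graph. All these objects are $C^k$, jointly with parameters. They depend continuously on $X_1,X_2$ and inherit their periodicities.

First extend the system to all $y_d,J\in\mathbb R$. In the function $K-\frac12a_dy_d^2-\nu J-\frac12bJ^2$, replace $y_d,J$ by $\chi(y_d),\chi(J)$, where $\chi$ is smooth, increasing, bounded by $R$, and equal to the identity on $[1-R,R-1]$. The new system is Hamiltonian and satisfies (2) with errors $O(\delta)$. All orbit segments used in §5 lie where it equals the original system.

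Cut off the nonlinear terms outside a small fixed neighbourhood of $z_1=\dots=z_{d-1}=0$. Apply the theorem successively to $z_1,\dots,z_{d-1}$, using the time $\lambda_is$ at step $i$. At that step the earlier variables are $o(1)$, and the vector field of the later variables has derivatives $O(\delta)$. We obtain a radius $\rho\in(0,\frac12)$, depending only on the model, and an invariant graph
$$M=\{z_i=\zeta_i(z_d,\varphi,J,s),\ i<d\},\qquad \zeta_i=o(1)\ \text{in }C^{\ell+10}.$$
It consists exactly of the orbits that stay in $\{|z_i|\le\rho,\ i<d\}$ for all time.

Composing the local stable fibres of the successive steps gives a small *stable disc* $\mathcal D(m)$, depending continuously on $m\in M$. The forward flow maps these discs into one another and shrinks them to points. An orbit that stays in $\{|z_i|\le\rho/2,\ i<d\}$ in the future eventually lies in such a disc. If $d=1$, then $M$ is the whole space and $\mathcal D(m)=\{m\}$.

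**Lemma 5.** *At fixed $s$, the form $d\alpha|_M$ is $o(1)$-close in $C^1$ to $dy_d\wedge dx_d+dJ\wedge d\varphi$.*

*Proof.* Write the variational equation along an orbit in $M$ as $\dot v_i=\sum_jD_{ij}v_j$. By (2), $\|D_{ij}\|\le C\lambda_i$. Since the system is Hamiltonian, $\lambda_i\|D_{ij}\|=\lambda_j\|D_{ji}\|$. Hence, for $i<d$ and $j\ne i$,
$$\|D_{ij}\|\le C\min(\lambda_i,\lambda_j^2/\lambda_i)\le C\delta\lambda_j .$$
Also $D_{ii}/\lambda_i$ is close to a fixed saddle matrix.

A solution tangent to $M$ satisfies $|v(s)|\le Ce^{C|s|}|v(0)|$, with time measured from the point considered. In the norm $\|v\|=\sup_se^{-C|s|}|v(s)|$, variation of constants gives
$$\lambda_i\|v_i\|\le C\delta\sum_{j\ne i}\lambda_j\|v_j\|\qquad(i<d).$$
Summing over $i<d$ gives $\lambda_iD\zeta_i=O(\delta)$. Since $D^2\zeta_i$ is bounded, $\lambda_i\,dy_i\wedge dx_i|_M=O(\delta)$ in $C^1$. ∎

In the rotating coordinate $\varphi-\nu s$, the flow on $M$ is a small perturbation of a fixed pendulum times the shear $\dot\varphi=bJ$, $\dot J=0$. Rescale $\varphi$ by a small constant and apply the integral manifold theorem once more, at $z_d=0$.

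This gives an invariant graph $N$ over $(\varphi,J,s)$, consisting of the orbits that stay in $\{|z_i|\le\rho,\ i\le d\}$. Its stable and unstable manifolds $W^s,W^u$ *inside $M$* are hypersurfaces with one-dimensional fibres. On bounded pieces of the separatrices, all these objects are close to those of the product system.

By Lemma 5, the slices of $N$ are symplectic. Subtracting an exact form from $\alpha$, we arrange that
$$\alpha|_N=\alpha_1\,d\varphi+\alpha_2\,ds,\qquad\partial_J\alpha_1>0 .$$

### 3.2 The inner dynamics

Let $T$ be the period map of $N\cap\{s=0\}$. It is an exact twist map, with twist $b\eta(1+o(1))$. Fix $L\in\eta\mathbb N\cap[1,2]$. Then $T^{L/\eta}$ is $C^\ell$-close to $(\varphi,J)\mapsto(\varphi+\nu L+bLJ,J)$. We use two classical theorems (see [H], [KH]).

**Moser's theorem.** Within $o(1)$ of any circle $J=\text{const}$, the map $T^{L/\eta}$ has an invariant circle on which it is minimal. This circle is also $T$-invariant, because an invariant circle with a given irrational rotation number is unique. We call its orbit under the flow a *KAM torus*.

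**Birkhoff's theorem.** Essential invariant circles are Lipschitz graphs, here with a constant depending only on the model. Moreover, in a compact invariant annulus, let an invariant continuum contain one boundary circle and miss the other. Then the complementary component containing the other circle has an invariant Lipschitz graph as its frontier.

### 3.3 Homoclinic jumps

Let $\Sigma$ be the part of $M\cap\{x_d=\pi\}$ near the separatrix going from $x_d=0$ to $x_d=2\pi$. It is transverse to the flow, so $d\alpha|_\Sigma$ is symplectic.

For $y\in N$ with $|J|\le6$, follow the unstable and stable fibres of $y$ along this separatrix. Let $e^u(y)$ and $e^s(y)$ be the points where they meet $\Sigma$. The maps $e^u,e^s$ are embeddings onto hypersurfaces of $\Sigma$.

On each three-dimensional slice $\Sigma\cap\{s=\text{const}\}$, the kernel of $d\alpha$ is $C^1$-close to the $y_d$-direction, by Lemma 5. Follow it from $e^u(y)$ to $e^s(N)$, and call the endpoint $e^s(g(y))$. The map $g$ preserves $s$, and at fixed $s$ it is $C^1$-close to a rotation in $\varphi$.

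Let $S(y)$ be the integral of $\alpha$ along the unstable fibre from $y$ to $e^u(y)$, then along this short segment, and then along the stable fibre to $g(y)$. We claim that
$$dS=g^*\alpha-\alpha+\Pi\,ds,\tag{3}$$
where $\Pi(y)$ vanishes exactly when $e^u(y)\in e^s(N)$, and otherwise its sign records the side of $e^s(N)$ on which $e^u(y)$ lies.

Indeed, the fibres lie in the kernels of $d\alpha|_{W^u}$ and $d\alpha|_{W^s}$, because $d\alpha$ is invariant and the fibres contract faster than other tangent vectors can grow. So in Stokes' formula only the short segment contributes. If $v$ is tangent to that segment, then $d\alpha(\cdot,v)|_\Sigma$ is a nonzero multiple of $ds$. This proves the claim.

### 3.4 Generating functions

Let $A_0(\varphi,\varphi')$ be the generating function of $T$, that is, the integral of $\alpha$ along the orbit segment from the angle $\varphi$ to the angle $\varphi'$.

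For $s\in[0,\eta]$ define a second map. Flow in $N$ from time $0$ to time $s$, reaching a point $y$. Jump to $g(y)$, and then flow until time $L$. This map is $C^1$-close to a shear with twist $bL$. By (3), it has the generating function $A_1(\varphi,\varphi',s)$ equal to $S(y)$ plus the integrals of $\alpha$ along the two orbit segments.

For both functions, the derivatives in $\varphi$ and $\varphi'$ are $-\alpha_1$ at the initial point and $\alpha_1$ at the final point.

In each case restrict $\varphi'-\varphi$ to the interval that corresponds to $|J|\le4$ for the limiting shear. Modulo simultaneous translation of $\varphi,\varphi'$ by $2\pi$, this gives compact sets of *edges* $\mathcal E_0=\{(\varphi,\varphi')\}$ and $\mathcal E_1=\{(\varphi,\varphi',s)\}$. They do not depend on $H$.

Let $\gamma$ be a $T$-invariant graph in $|J|\le3$. Its orbit under the flow is a Lipschitz torus $\Gamma=\{J=\gamma(\varphi,s)\}$ on which $\alpha$ is closed. Write $\alpha|_\Gamma=dU$, where
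$$U(\varphi,s)=c\varphi+\kappa s+u(\varphi,s)$$
and $u$ is periodic and $C^{1,1}$. Regard $U$ and $\gamma$ as functions of the coordinates $(\varphi,s)$ of a point of $N$. For $y\in\Gamma$ put
$$F(y)=S(y)+U(y)-U(g(y)),\qquad\Delta(y)=J(g(y))-\gamma(g(y)).$$
Both functions are single-valued on $\Gamma$. Use $(\varphi',s)=(\varphi(g(y)),s)$ as bi-Lipschitz coordinates on $\Gamma$. By (3),
$$dF=g^*(\alpha-dU)+\Pi\,ds=\beta_1\Delta\,d\varphi'+(\beta_2\Delta+\Pi)\,ds,\tag{4}$$
where $\beta_1>0$ and $\beta_2$ are Lipschitz. Thus $F$ is $C^{1,1}$ in these coordinates.

Let $\mathcal C\subset\Gamma$ be the set where $F$ is minimal. By (4), $\Delta=\Pi=0$ on $\mathcal C$. We have
$$A_0(\varphi,\varphi')\ge U(\varphi',\eta)-U(\varphi,0),\tag{5}$$
$$A_1(\varphi,\varphi',s)\ge U(\varphi',L)-U(\varphi,0)+\min F.\tag{6}$$
Equality holds in (5) for the edges of $T|_\gamma$. It holds in (6) for the edges that start on $\gamma$ and jump at a point of $\mathcal C$.

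To see this, minimize $A_j$ minus the difference of the two $U$-terms over $(\varphi,\varphi')$. The sign of the $\varphi'$-derivative excludes a minimum on the boundary. At a critical point both ends of the edge lie on $\gamma$, so the value is $0$ for $j=0$ and $F(y)$ for $j=1$.

### 3.5 Dependence on $H$

The manifolds, maps and generating functions above are defined for every $K$ that is $C^\ell$-close to the given one. Along finite-dimensional families they are $C^5$ in the point and the parameter, and they depend continuously on the family. Their first variations are continuous linear functions of the variation $\dot K\in C^\ell$.

Since $\dot K=\dot H/\partial_eH$ and $\bigcup\mathcal P_D$ is dense, we get the following principle.

> Finitely many first variations that are linearly independent on $C^\ell$ are linearly independent on some $\mathcal P_D$.

So independence can be tested with compactly supported perturbations. Extend a function on $N$, or on $M$, so that its differential at fixed $s$ vanishes on the symplectic normal bundle. The extension can be taken $C^\ell$. Adding it to $K$ leaves that manifold invariant, and hence unchanged, by the characterizations in §3.1. We use two kinds of test.

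**(T1)** Time-dependent functions on $N$ realize any infinitesimal change of $A_0$ supported in small discs.

**(T2)** Given a function $\psi$ on $\Sigma$, take the function on $M$, supported in a flow box just before $\Sigma$, equal to $\psi$ times a bump function of the flow time with integral one. This does not change $N$, its flow, or $e^s$. To first order, it displaces the orbits arriving at $\Sigma$ by the Hamiltonian vector field of $\psi$. Taking this field in the $y_d$-direction, we can vary $\Pi$ independently at any finite set of its zeros. Moreover,
$$\dot A_0=0,\qquad\dot A_1=-\psi(e^u(y))\quad\text{at an edge that jumps at a zero $y$ of }\Pi.\tag{7}$$

To check (7), deform the unstable fibre from $y$ to $e^u(y)$ inside its orbit under the flow, a surface on which $d\alpha$ vanishes. Replace it by a backward orbit segment in $N$, a piece of local fibre, and a forward orbit segment ending at $e^u(y)$. In the first variation of the action, the terms involving $d\alpha$ vanish on every piece, since the short segment has length zero. The endpoint terms vanish because $\varphi,\varphi'$ are fixed. What remains is $-\int\dot K\,ds=-\psi(e^u(y))$.

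## 4. The exceptional Hamiltonians

**Lemma 6.** *Outside a thin set of $H$, the following hold in $|J|\le3$.*

*(a) $\Pi$ does not vanish identically on any orbit segment of $N$.*

*(b) $T$ has no invariant graph with rational rotation number.*

*Proof.* Consider $m+2$ equations in $H$ and $m$ auxiliary unknowns, with $C^1$ dependence as in §3.5. The set of $H$ having a solution at which the derivative in $H$ is onto is thin. Indeed, restrict $H$ to a closed ball and the unknowns to a compact set, and require the derivative on $\mathcal P_D$ to have a right inverse of norm at most $j$. The resulting set of $H$ is closed, and it is elementary by the implicit function theorem. Countably many such sets suffice.

(a) If (a) fails, then $\Pi$ vanishes along some orbit at four nearby rational times. These are four equations in the two coordinates of the initial point. They are independent by (T2).

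(b) Suppose $\gamma$ has rotation number $p/q$ in lowest terms. By (5), each periodic orbit in $\gamma$ minimizes the periodic action $\mathcal W=\sum_{j=0}^{q-1}A_0(\varphi_j,\varphi_{j+1})$.

Suppose first that one of these minima is degenerate. By the twist condition and the Perron–Frobenius theorem, its Hessian has a unit null vector $\xi$ with positive entries. Minimality gives
$$D\mathcal W=0,\qquad D^2\mathcal W\,\xi=0,\qquad D^3\mathcal W(\xi,\xi,\xi)=0.$$
These are $2q+1$ equations in $2q-1$ unknowns. They are independent, since (T1) lets us add $\sum_j\psi(\varphi_j)$ to $\mathcal W$, with arbitrary 3-jets of $\psi$ at the distinct points $\varphi_j$. So this case is thin.

Otherwise the periodic orbits in $\gamma$ are nondegenerate minima. They are therefore hyperbolic [MM] and finite in number. An arc of $\gamma$ between consecutive periodic points is then an unstable branch contained in a stable manifold.

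Choose two points of the local unstable branch, on distinct orbits and at rational arclength from the saddle. A suitable iterate of each lies on the local stable manifold. These are two equations with no unknowns. They are independent, by (T1) applied near one intermediate point of each orbit. By separability, countably many such systems cover all cases. ∎

The next lemma is the key step.

**Lemma 7.** *Outside a thin set of $H$, there is no invariant graph $\gamma$ in $|J|\le3$, with irrational rotation number, such that $\mathcal C$ meets every orbit segment in $\Gamma$ of some fixed length $L'$.*

*Proof.* **An auxiliary variational problem.** Call a probability measure $\mu$ on $\mathcal E_0\sqcup\mathcal E_1$ *closed* if its $\varphi$- and $\varphi'$-marginals on $\mathbb T$ agree. The closed measures form a compact set independent of $H$. Let $A^H$ equal $A_j$ on $\mathcal E_j$. For $(c,a)\in\mathbb R^2$ define
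$$\Phi(H,c,a)=\min_{\mu\ \rm closed}\int\big(A^H-c(\varphi'-\varphi)-a\,\mathbf 1_{\mathcal E_1}\big)\,d\mu .$$
To each $\mu$ associate the linear functional $\mathcal L_\mu=\int D_HA^H\,d\mu$.

Let $\mathcal Z_{D,j}$ be the set of $H$ for which, for some $|c|,|a|\le j$, there are five minimizing measures whose functionals $\mathcal L_\mu|_{\mathcal P_D}$ have Gram determinant at least $1/j$. By compactness, $\mathcal Z_{D,j}$ is closed. We claim it is elementary.

Let $\mathcal V\supset\mathcal P_D$ be finite-dimensional. On its domain in $(H+\mathcal V)\times\mathbb R^2$, the function $\Phi$ is a minimum of uniformly $C^2$ functions, so it is semiconcave. Each minimizing measure gives a supergradient. At the points defining $\mathcal Z_{D,j}$, the superdifferential therefore has dimension at least $4$.

For a semiconcave function of $m$ variables, the set where the superdifferential has dimension at least $k$ has Hausdorff dimension at most $m-k$ [AAC]. Here this bound is $\dim\mathcal V+2-4$. Projecting to $H+\mathcal V$ proves the claim.

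It remains to show that if a graph $\gamma$ as in the statement exists, then $H$ lies in some $\mathcal Z_{D,j}$.

**Choice of parameters.** Take $c,\kappa,u$ from the primitive $U$ of $\gamma$, and put $a=\kappa(L-\eta)+\min F$. By (5) and (6), the integrand defining $\Phi$ is everywhere at least
$$\kappa\eta+u(\varphi',0)-u(\varphi,0).$$
Hence every closed measure supported on edges where (5) or (6) is an equality is minimizing.

**Five minimizing measures.** The circle homeomorphism $T|_\gamma$ has a unique minimal set, which is the limit set of each of its orbits. Choose five points of this set on distinct orbits. Around them choose closed arcs of $\gamma$ so small that their orbits over the time interval $[0,L']$ are pairwise disjoint. Let $\mathcal C_1,\dots,\mathcal C_5$ be the intersections of these five sets with $\mathcal C$.

Every orbit in $\Gamma$ enters the $i$th arc within a bounded time. By hypothesis, it then meets $\mathcal C_i$ within a further time $L'$.

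Fix $i$ and build an infinite path of edges, starting on $\gamma$. If the orbit of the current point meets $\mathcal C_i$ during the next period, take the $\mathcal E_1$-edge that jumps there. It ends on $\gamma$, because $\Delta=0$ on $\mathcal C$. Otherwise take the edge of $T$.

Let $\mu_i$ be a limit of the empirical measures of this path. It is closed and supported on equality edges, so it is minimizing. The waiting times between jumps are bounded, so $\mu_i(\mathcal E_1)>0$. All $\mathcal E_1$-edges in its support jump at points of $\mathcal C_i$.

**Independence.** The compact sets $e^u(\mathcal C_i)$ are pairwise disjoint. Apply (T2) with $\psi_j=1$ on $e^u(\mathcal C_j)$ and $\psi_j=0$ on the other four sets. By (7), $\mathcal L_{\mu_i}$ takes the value $-\mu_i(\mathcal E_1)\neq0$ on this test if $i=j$, and $0$ otherwise. So the five functionals are independent, and by §3.5 they are independent on some $\mathcal P_D$. ∎

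**Corollary 8.** *Let $H$ lie outside the thin sets of Lemmas 6 and 7. For every invariant graph $\gamma$ in $|J|\le3$, there is a closed disc in $\Gamma$ on whose boundary $(\Delta,\Pi)$ does not vanish and has nonzero winding number.*

*Proof.* Suppose some regular level of $F$ has a contractible component. Then $dF$ has winding number one along it, and (4) gives the conclusion.

Suppose instead that no such component exists. The rotation number of $\gamma$ is irrational by Lemma 6, so $F$ is nonconstant by Lemma 7. Sard's theorem holds for $C^{1,1}$ functions of two variables [Ba]. Hence there are distinct regular values tending to $\min F$. Choose a component $\sigma_j$ of each corresponding level.

The $\sigma_j$ are disjoint essential simple closed curves. In the universal cover, a lift of each $\sigma_j$, $j\ge2$, therefore separates any two consecutive lifts of $\sigma_1$. Orbits have an irrational asymptotic direction, uniformly in the initial point. So there is $L'$ such that every orbit segment of length $L'$ crosses two consecutive lifts of $\sigma_1$.

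Such a segment meets every $\sigma_j$, and by compactness it meets $\mathcal C$. This contradicts Lemma 7. ∎

## 5. Proof of Theorem 4

Suppose $H$ avoids the thin sets of §4 for every window of the chain. Let $W$ be the open set of points reached from $O$ by forward orbits. We show that $W$ meets the last window.

In a given window, let $N_0\subset N$ be the compact region between two KAM tori near $J=-2$ and $J=2$. In the unmodified part of $M$, let $W'$ be the set of $m$ such that $\mathcal D(m)$ meets $W$. It is open, and forward invariant along orbit segments that stay in that part.

Let $Y^\circ$ be the set of points of $\operatorname{int}N_0$ whose local stable fibre meets $W'$, and let $Y$ be its closure. The set $Y^\circ$ is open and forward invariant. By Poincaré recurrence its recurrent points are dense in it, so $Y$ is invariant in both time directions.

We prove by induction along the chain:

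> $(\ast)$ $Y$ contains an invariant torus in $|J|<\frac14$ whose section $\gamma_0$ at $s=0$ is an essential circle.

In the first window $Y=N_0$, so $(\ast)$ holds. In the last window, $(\ast)$ implies that $W$ meets $O'$. Assume now that $(\ast)$ holds in some window.

**Step 1: $W'$ accumulates on unstable fibres.** The inclination lemma (see [GLS]) concerns an arc crossing $W^s$ transversally at a point of the fibre of $y$. It says that the image of the arc at a large time $t$ contains an arc arbitrarily close to the local unstable fibre of $y(t)$.

Apply it at recurrent points of $Y^\circ$, and use continuity of the fibres. It follows that, for every $y\in Y$, the local unstable fibre of $y$ is a uniform limit of arcs in $W'$. Flowing forward to $\Sigma$, we obtain:

> For every compact orbit segment $\sigma\subset Y$, the curve $e^u(\sigma)$ is a uniform limit of arcs in $W'\cap\Sigma$.

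**Step 2: jumps.** Let $\Gamma\subset Y$ be the torus of an invariant graph, with $g(\Gamma)\subset\operatorname{int}N_0$. Let $Z\subset\Gamma$ be the closed set of points in every neighbourhood of which $\Pi|_\Gamma$ takes both strict signs. We claim that
$$g(Z)\subset Y.\tag{8}$$

Take a small flow box in $\Gamma$ around $y\in Z$. The orbit segments in it on which $\Pi$ is somewhere positive form a nonempty open set. So do those on which $\Pi$ is somewhere negative. By Lemma 6(a) these two sets cover all the segments. By connectedness, some segment $\sigma$ carries both signs.

The curve $e^u(\sigma)$ joins the two sides of $e^s(N)$. By Step 1, $W'$ therefore meets $e^s(N)$ arbitrarily close to $e^u(y)=e^s(g(y))$. If $e^s(y')\in W'$, then a forward image of $y'$ lies in $Y^\circ$, so $y'\in Y$. This proves (8).

**Step 3: a continuum rising from $\Gamma$.** Off $Z$, the function $\Pi$ is locally nonnegative or locally nonpositive, and not both, by Lemma 6(a). Let $\widetilde\Pi$ be this local sign times $\min(1,\operatorname{dist}(\cdot,Z))$, extended by zero on $Z$. It is continuous, its zero set is exactly $Z$, and $\Pi\widetilde\Pi\ge0$.

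On the boundary of the disc of Corollary 8, the linear homotopy from $(\Delta,\Pi)$ to $(\Delta,\widetilde\Pi)$ has no zero. So $(\Delta-t,\widetilde\Pi)$ has nonzero degree on the disc for $0\le t\le t_0$, if $t_0>0$ is small. By the Leray–Schauder continuation principle, its zeros contain a continuum joining $t=0$ to $t=t_0$.

Apply $g$ and use (8). We get a continuum in $Y$ that contains a point of $\Gamma$ and a point strictly above $\Gamma$. The time $s$ lifts to a continuous real function on the disc, so we can slide this continuum along the flow into $\{s=0\}$. Thus:

> $Y\cap\{s=0\}$ contains a continuum that meets both $\gamma$ and the region above $\gamma$.

**Step 4: crossing the window.** Let $\Gamma_1$ be a KAM torus near $J=1$, with section $\gamma_1$. Let $Y_0$ be the connected component of $Y\cap\{s=0\}$ containing $\gamma_0$. It is $T$-invariant.

Suppose $Y_0$ misses $\gamma_1$. Birkhoff's theorem then gives an invariant graph $\gamma\subset Y_0$ below $\gamma_1$, with no point of $Y_0$ strictly between $\gamma$ and $\gamma_1$. This contradicts Step 3. So $Y_0$ meets $\gamma_1$, and minimality gives $\Gamma_1\subset Y$.

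**Step 5: passing to the next window.** Mark the objects of the next window with a tilde. Each point of $\Gamma_1$ is a limit of recurrent points $y\in Y^\circ$ lying between KAM tori near $J=\frac12$ and $J=\frac32$. By the overlap condition and the characterization of $\widetilde N$, the orbit of such a point $y$ lies in $\widetilde N\cap\{|\widetilde J|<\frac34\}$.

Some orbit in $W$ is forward asymptotic to $y$. By §3.1, it eventually lies in a stable disc $\widetilde{\mathcal D}(m)$. The orbit of $m$ in turn eventually lies on the local stable fibre of a point $\tilde y\in\operatorname{int}\widetilde N_0$. Then $\tilde y\in\widetilde Y^\circ$, and its orbit is asymptotic to that of $y$. Since $y$ is recurrent, $y\in\widetilde Y$.

Hence $\Gamma_1\subset\widetilde Y$, which is $(\ast)$ for the next window. ∎

## 6. Windows along a resonance

**Lemma 9.** *Let $u_1,\dots,u_d\in\mathbb R^n$ be linearly independent. There are numbers $r\to\infty$ and integer vectors $k_1,\dots,k_d$, depending on $r$ and forming part of a basis of $\mathbb Z^n$, such that $k_i/r\to u_i$.*

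*Proof.* By approximation and scaling, we may assume the $u_i$ are integer vectors. By the Smith normal form, we may assume $u_i=n_ie_i$ with $n_i\in\mathbb Z$. For integer $r$, take $k_i=ru_i+e_{i+1}$. The minor formed by the coordinates $2,\dots,d+1$ equals one. ∎

Let $h(I)$ be analytic, with $h(I_0)=E$. Let $k_1,\dots,k_n$ be a basis of $\mathbb Z^n$ such that
$$k_i\cdot\nabla h(I_0)=0\quad(i\le d),\qquad w:=k_n\cdot\nabla h(I_0)>0 .$$
Assume that $D^2h(I_0)$ is nondegenerate on $\nabla h(I_0)^\perp$ and on each span of $k_1,\dots,k_i$, for $i\le d$.

Put $q_i=k_i\cdot\theta$ and $I=I_0+\sum p_ik_i$. Write $p=(p_1,\dots,p_{d+1})$ and $q=(q_1,\dots,q_{d+1})$. Solve $h=E$ as $p_n=-K_0(p)$.

The Hessian $D^2K_0(0)$ represents $w^{-1}D^2h(I_0)$ on $\nabla h(I_0)^\perp$, in a basis that starts with $k_1,\dots,k_d$. Its leading principal minors are therefore nonzero. Hence the resonance $\{\partial_{p_i}K_0=0,\ i\le d\}$ is locally a curve $p_*(t)$, parametrized by $t=p_{d+1}$. Along it,
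$$D^2K_0=B^{\mathsf T}\operatorname{diag}(a_1,\dots,a_d,b)\,B,$$
where $B$ is upper triangular with unit diagonal and all entries are smooth in $t$. Differentiating the resonance equations gives $Bp_*'(t)=e_{d+1}$.

Suppose we are given functions
$$V_i=\operatorname{Re}\big(C_i(q_1,\dots,q_{i-1})e^{\mathrm iq_i}\big)\quad(i\le d),\qquad V_{d+1}=0,$$
with $C_i$ trigonometric polynomials. Choose $q_1^*,\dots,q_d^*$ successively, taking $q_i^*$ to be the critical point of $V_i(q_1^*,\dots,q_{i-1}^*,\cdot)$ at which $a_i(0)\,\partial_{q_i}^2V_i<0$. This is possible provided that
$$C_i(q_1^*,\dots,q_{i-1}^*)\ne0\qquad(i\le d).\tag{9}$$
Put $q_{d+1}^*=0$. Then the numbers $a_i(0),b(0)$ and the functions $f_i(x)=-\partial_{q_i}V_i(q^*+B(0)^{\mathsf T}x)$ form a model.

Now suppose that a level $\{H=E\}$ is given by $p_n=-K_0(p)-K_1(q,p,q_n)$. Given positive scales $\epsilon_1,\dots,\epsilon_d$, put $\epsilon_{d+1}=\epsilon_d$. Define coordinates centred at $p_*(t)$ by
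$$x=(B^{\mathsf T})^{-1}(q-q^*),\qquad\epsilon_iy_i=\big(B(p-p_*(t))\big)_i,\qquad s=\epsilon_dq_n,\tag{10}$$
with $(\varphi,J)=(x_{d+1},y_{d+1})$ and $\lambda_i=\epsilon_i/\epsilon_d$.

**Lemma 10.** *Given $\delta>0$, the coordinates (10) define a $\delta$-window if the following are small enough:*

- *the numbers $|t|$, $\epsilon_1^2/\epsilon_d$, and $\epsilon_{i+1}/\epsilon_i$ for $i<d$;*
- *the functions $\epsilon_d^{-1}\partial_pK_1$ and $\epsilon_i^{-2}\partial_{q_i}K_1-\partial_{q_i}V_i$, $i\le d+1$, on the window, together with their derivatives up to order $2\ell$ in $q$ and $p/\epsilon_1$.*

*If in addition the ratios $\epsilon_i(t+\epsilon_d(t))/\epsilon_i(t)$ are close enough to $1$, then the windows at $t$ and $t+\epsilon_d(t)$ overlap as required in a chain.*

*Proof.* On the window, $p-p_*=O(\epsilon_1)$, and $\nabla K_0(p_*)$ is a multiple of $e_{d+1}$. Taylor's formula gives
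$$\frac{dx}{dq_n}=\nabla K_0(p_*)+(a_1\epsilon_1y_1,\dots,a_d\epsilon_dy_d,\,b\epsilon_dJ)+O(\epsilon_1^2)+O(|\partial_pK_1|).$$
Since $B$ is triangular,
$$\epsilon_i\frac{dy_i}{dq_n}=-\partial_{q_i}K_1-\sum_{j>i}B_{ij}\,\partial_{q_j}K_1=-\epsilon_i^2\big(\partial_{q_i}V_i+o(1)\big).$$
These estimates also hold for the derivatives in the window variables. Passing to the time $s$ gives (2).

From one centre to the next, $B$ changes by $O(\epsilon_d)$, and
$$B\big(p_*(t+\epsilon_d)-p_*(t)\big)=\epsilon_de_{d+1}+O(\epsilon_d^2).$$
Hence $B(p-p_*)$ changes by $-\epsilon_de_{d+1}+O(\epsilon_1\epsilon_d)$, and $x$ changes by $O(\epsilon_d)$. This gives the overlap condition. ∎

## 7. Proofs of the main theorems

### Proof of Theorem 2

**Density.** Perturb $Q$ so that it is nondegenerate on $\omega^\perp$. Since $\omega$ has entries of both signs, there is $v\in\omega^\perp$ with positive entries and $Q(v,v)\ne0$.

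The $Q$-orthogonal complement of $v$ in $\omega^\perp$ has dimension $d$. Choose an Auerbach basis $u_1,\dots,u_d$ of it for the $\ell^1$ norm. Thus $|u_i|=1$ and $|\sum n_iu_i|\ge\max|n_i|$. Perturb $Q$ on this complement, keeping $v$ orthogonal to it, so that $Q$ is nondegenerate on each span of $u_1,\dots,u_i$.

Put $\tau_i=1+i/(10d)$ and apply Lemma 9 to the vectors $\tau_iu_i$. Uniformly in the integers $n_j$,
$$\Big|\sum n_jk_j\Big|\ge(1-o(1))\,r\max_j\tau_j|n_j|,\qquad |k_i|=(1+o(1))\,r\tau_i .$$
So for large $r$, the shortest vectors of $\Lambda_d\setminus\Lambda_{i-1}$ lie in $\pm k_i+\Lambda_{i-1}$ and have length $(1+o(1))r\tau_i$. Replacing $k_i$ by one of them gives (i).

In the rational plane $\Lambda_d^\perp$, choose $\omega_r$ with irrational direction so that $\omega_r\to\omega$. Then $\omega_r^\perp\cap\mathbb Z^n=\Lambda_d$. Conditions (ii) and (iii) hold for $(\omega_r,Q)$ when $r$ is large, by continuity.

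**Construction of chains.** The random terms do not change $(\omega,Q)$. A local analytic symplectic change of variables puts the random Hamiltonian in resonant Birkhoff normal form up to degree $m_d$:
$$h(I)+\sum_{k\in\Lambda,\ 0<|k|\le m_d}\big(c_k+O(I)\big)\prod_jI_j^{|k^{(j)}|/2}\,e^{\mathrm ik\cdot\theta}+O(|z|^{m_d+1}).$$
Here $k^{(j)}$ is the $j$th entry of $k$, and $h=\omega\cdot I+\frac12Q(I,I)+\cdots$ is a polynomial.

By (ii), the setting of §6 applies with $I_0=0$ and $E=0$. By (iii), after choosing the sign of $k_{d+1}$, the resonant curve is $I(t)=tv+O(t^2)$, where $v$ has positive entries. For $t>0$ set
$$\epsilon_i=t^{m_i/4},\qquad V_i=\frac1w\sum_{k\in\pm k_i+\Lambda_{i-1},\ |k|=m_i}c_k\prod_jv_j^{|k^{(j)}|/2}\,e^{\mathrm ik\cdot\theta}.$$

Condition (9) holds almost surely. Indeed, $c_k$ is a nonzero constant times the corresponding complex Taylor coefficient of degree $|k|$, plus a function of the coefficients of lower degree. The angles $q_1^*,\dots,q_{i-1}^*$ depend only on coefficients of degree less than $m_i$. Once those are fixed, the left side of (9) is a nonconstant affine function of the coefficients of degree $m_i$.

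We now check the hypotheses of Lemma 10 as $t\to0$. By (i), $m_1>4$. Hence $\epsilon_1=o(t)$, and $I/t=v+o(1)$ on the window. In this region $K_1=O(t^{m_1/2})$, and this bound is preserved by $\partial_q$ and $t\partial_p$. Since $m_d<2m_1-4$,
$$\epsilon_1^2=o(\epsilon_d),\qquad\partial_pK_1=O(t^{m_1/2-1})=o(\epsilon_d).$$

Next, $\partial_{q_i}K_1=\partial_{q_i}H/\partial_{p_n}H$, and $\partial_{p_n}H=w+o(1)$. By (i), the terms of lowest degree that depend on $q_i$ are exactly those in $V_i$. Only the remainder depends on $q_{d+1}$. Therefore
$$\partial_{q_i}K_1=\epsilon_i^2\big(\partial_{q_i}V_i+o(1)\big)\qquad(i\le d+1),$$
together with the required derivatives. Finally, $\epsilon_{i+1}/\epsilon_i\to0$ for $i<d$, and $\epsilon_i(t+\epsilon_d)/\epsilon_i(t)\to1$.

So almost surely there is $t_0>0$ with the following property. Starting from any $t\in(0,t_0)$ and iterating $t\mapsto t+\epsilon_d(t)$ until $t_0$ is passed, we obtain a chain. These chains start arbitrarily near the origin and end outside a fixed ball.

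**Conclusion.** Let $X$ be a small punctured ball. Let $\mathcal P_D$ be the span of the monomials of degrees $5,\dots,D$. Let $\mathcal B$ be the closure of $\bigcup\mathcal P_D$ in the supremum norm on a small complex polydisc containing $\overline X$. The random series lies in $\mathcal B$. The union of the $\mathcal P_D$ is dense in $C^\infty(X)$, since it contains $|z|^6$ times every polynomial.

By Fubini's theorem in the coefficients of degree at most $D$, each elementary set has probability zero. Apply Theorem 4 to the countably many pairs $O=\{|z|<1/j\}$, $O'=\{|z|>1/j'\}$. Almost surely, there are orbits that start arbitrarily near the origin and leave a fixed ball. ∎

### Proof of Theorem 1

Suppose first that $H$ has the form (1). Adding a small linear function of $I$, we make $\omega$ have entries of both signs and no resonance of order $\le4$. Near such a Hamiltonian, $Q$ depends continuously on $\omega$, and adding $\frac12Q'(I,I)$ to $H$ adds $Q'$ to $Q$. So a small polynomial in $I$ makes the pair admissible. Now apply Theorem 2 with $\rho_\alpha=\varepsilon'/|\alpha|!$ and $\varepsilon'$ small.

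In the general case, a small quadratic perturbation makes the Hessian nondegenerate and indefinite, and the eigenvalues of the linearized field simple. If some eigenvalue is not purely imaginary, then one has positive real part and the origin is unstable. Otherwise a linear symplectic change of variables gives the form (1), up to a constant. ∎

### Proof of Theorem 3

Let $X=\mathbb T^n\times(\mathbb D\cap\mathbb R^n)$, $H_0=h$, $\mathcal B=\mathcal A$ and $E=h(I_*)$. Let $\mathcal P_D$ consist of the real polynomials of degree at most $D$ in $I$ and $e^{\pm\mathrm i\theta_j}$. Their union is dense in $\mathcal A$ and in $C^\infty(X)$.

**Chains exist for an open dense set of $f$.** Fix $f_0\in\bigcup\mathcal P_D$. Choose a $D^2h(I_*)$-orthogonal basis of $\nabla h(I_*)^\perp$, and apply Lemma 9 to its first $d$ vectors. For large $r$, the resulting lattice $\Lambda$ contains no nonzero Fourier mode of $f_0$.

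By the nondegeneracy assumption, $I\mapsto[\nabla h(I)]$ is a local diffeomorphism from $\{h=E\}$ to projective space near $I_*$. So there is $I_0$ near $I_*$ on this level with $\nabla h(I_0)^\perp\cap\mathbb Z^n=\Lambda$. The setting of §6 applies at $I_0$.

Take $V_i=w^{-1}\cos q_i$. This fixes a model, and hence $\delta$. For small $\mu>0$ put
$$f_1=f_0+\sum_{i=1}^d\mu^{2i}\cos q_i,\qquad\epsilon_i=\mu^i\sqrt\varepsilon .$$
The finitely many nonzero modes of $f_0$ are nonresonant near $I_0$. One averaging step, $O(\varepsilon)$-close to the identity, transforms $h+\varepsilon f$ there into
$$h(I)+\varepsilon\Big(\bar f_0(I)+\sum_i\mu^{2i}\cos q_i+f-f_1\Big)+O(\varepsilon^2),$$
where $\bar f_0$ is the average of $f_0$ over $\theta$. Consequently, with all required derivatives,
$$K_1=O(\varepsilon),\qquad\epsilon_i^{-2}\partial_{q_i}K_1-\partial_{q_i}V_i=O\big(|t|+\mu^{-2d}(\|f-f_1\|+\sqrt\varepsilon)\big).$$

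Choose $\mu$ and $t_0$ small, then a small ball of functions $f$ around $f_1$, and finally $\varepsilon_0$ small. For all $f$ in this ball and all $0<\varepsilon<\varepsilon_0$, Lemma 10 gives a chain along $0\le t\le t_0$.

The windows have size $O(\sqrt\varepsilon)$ in the actions. So the chain goes from $O=\mathbb T^n\times B_0$ to $O'=\mathbb T^n\times B_1$, where $B_0,B_1$ are rational balls, at positive distance from each other and independent of $\varepsilon$. Since $f_0$ was arbitrary and $\mu$ arbitrarily small, the union $\mathcal O$ of these balls of functions is open and dense in $\mathcal A$.

**A generic ray avoids the exceptional set.** Apply Theorem 4 to all pairs of rational balls. This gives countably many elementary sets $\mathcal Z$. For each of them and each integer $j\ge1$, the set
$$\mathcal Z^{(j)}=\{f:\ h+\varepsilon f\in\mathcal Z\text{ for some }\varepsilon\in[1/j,j]\}$$
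is closed.

Let $\mathcal V\supset\mathcal P_D$ be finite-dimensional, with $D$ as in the definition of $\mathcal Z$. Then $\mathcal Z^{(j)}\cap\mathcal V$ is a locally Lipschitz image of $[1/j,j]\times\big(\mathcal Z\cap(h+\mathcal V)\big)$. Its Hausdorff dimension is therefore at most $\dim\mathcal V-1$. Every $f$ lies in some such $\mathcal V$, so $\mathcal Z^{(j)}$ has empty interior.

Removing all the sets $\mathcal Z^{(j)}$ from $\mathcal O$ leaves a residual set. For $f$ in it and every $0<\varepsilon<\varepsilon_0$, Theorem 4 gives an orbit of $h+\varepsilon f$ from $O$ to $O'$. Take any $0<l<\operatorname{dist}(B_0,B_1)$. ∎
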